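\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\bS}{\mathbb S}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ent}{ent}

\title[Hydrodynamic limit for linear extensions]{Hydrodynamic limit for the adjacent transposition chain on linear extensions}
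\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Karzanov--Khachiyan chain samples a linear extension of a partially ordered set by exchanging consecutive incomparable elements. We prove that it has a hydrodynamic limit on every poset whose width $w$ is small compared with its size $n$. From any initial state and uniformly in time, the rescaled ranks follow the gradient flow of the Cram\'er transform of the order polytope, with mean square error $O(\sqrt{w/n}\,\log^2(en/w))$. The condition $w=o(n)$ is also necessary for the ranks to be asymptotically deterministic.

For posets obtained by ordering a lattice or a Poisson process in $\R^d$ by a cone, we deduce convergence to a non-linear diffusion of logarithmic type, understood as an $\mathbb L^2$ gradient flow. This covers standard Young tableaux of skew shape in every dimension. The equation is explicit for planar tableaux, for random $d$-dimensional orders, and for causal sets in Minkowski space, where it is Lorentz invariant.
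\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the way in which a randomly shuffled list relaxes when its items are subject to precedence constraints. The constraints form a partially ordered set $P$ with $n$ elements, and the admissible lists are the linear extensions of $P$. The simplest shuffle picks two neighbours in the list and exchanges them if the constraints allow it. Karzanov and Khachiyan \cite{KK} proved that this chain mixes in polynomial time, and it is a standard way to sample linear extensions.

Much is known about the time needed to reach equilibrium. Bubley and Dyer \cite{BD} obtained the bound $O(n^3\log n)$ for a weighted version of the chain, and Wilson \cite{Wilson} obtained it for the original one. Lacoin \cite{Lacoin} proved cutoff when there are no constraints. Recently Wang \cite{Wang} found the optimal bound for a variant with long moves. These results do not describe the path followed on the way to equilibrium.

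After a number of steps of order $n^3$, the rank of an element can have changed by order $n$. One may ask whether the ranks evolve deterministically on this scale, and according to which equation. If $P$ is a disjoint union of long chains, the dynamics is a symmetric exclusion process with several colours, and the answer is given by the heat equation \cite{KL}. We know of no answer beyond situations that reduce to exclusion processes. In particular, there was none for standard Young tableaux, although their equilibrium limit shapes have been studied in detail \cite{PR,Sun,MPT,Gordenko}.

The usual methods \cite{KL} rest on a translation invariant local structure with finitely many conserved quantities. A general poset has no such structure. Even for a square Young diagram, consecutive entries of a tableau typically sit in distant cells, so the dynamics is not local in the plane of the diagram.

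\medskip

We answer the question for all posets. The ranks are asymptotically deterministic if and only if the width of $P$ is $o(n)$, and in that case they follow the gradient flow
\begin{equation}\label{eq:intro}
\dot m=-\nabla\Phi(m).
\end{equation}
Here $-\Phi(m)$ is the largest entropy of a probability density on the order polytope of $P$ with mean $m$. The error bound depends only on the ratio of width to size, and nothing is assumed on the initial state. See Theorem \ref{th:main}.

When $P$ is a large set of points of $\R^d$ ordered by a cone, \eqref{eq:intro} converges in turn to the flow
\begin{equation}\label{eq:PDE}
\partial_tu=\dv\big(\nabla\sigma(\nabla u)\big),
\end{equation}
where $\sigma$ is a convex surface tension with $\sigma(\lambda p)=\sigma(p)-\log\lambda$. See Theorem \ref{th:PDE}. For Poisson points, symmetry can determine $\sigma$ up to an additive constant, which does not affect the equation. This happens for the random $d$-dimensional orders of Winkler \cite{Winkler} and for the causal sets of Bombelli, Lee, Meyer and Sorkin \cite{BLMS} in Minkowski space. In the second case the right-hand side of \eqref{eq:PDE} is the $p$-d'Alembert operator with exponent $0$. Operators of this family are studied in \cite{Beran}, and the gradient flows of the associated energies have recently been constructed in \cite{BGMV}. Here such a flow arises from a Markov chain that sees only the causal order.

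\medskip

We estimate the time derivative of the $\mathbb L^2$ distance between the process and its candidate limit. This is the $H^{-1}$ method of Chang and Yau \cite{CY}, applied to interfaces by Funaki and Spohn \cite{FS} and to lozenge tilings by Laslier and Toninelli \cite{LT}. In the last two works, the sign of the derivative comes from a decomposition into translation invariant Gibbs measures. We replace that step by an inequality that holds in finite volume. It is proved by integrating the divergence of a Brenier map, as in the transport proofs of functional inequalities \cite{CE}, but separately on each simplex of Stanley's triangulation \cite{Stanley}. The outer faces produce the drift of the chain, and the inner faces are controlled by its entropy production. The width enters through a covering argument, in the spirit of \cite{CD}.

Related uses of convexity appear in \cite{ASZ} for diffusions with log-concave invariant measure, and in \cite{GOVW,FaS} for hydrodynamic limits of spin systems and of the exclusion process.

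\subsection*{Organization of the article}
Section \ref{sec:model} contains the definitions and the two main theorems. In Section \ref{sec:der} we bound the derivative of the $\mathbb L^2$ distance for an arbitrary poset, and in Section \ref{sec:width} we bring in the width. Theorem \ref{th:main} is proved in Section \ref{sec:concl}. Sections \ref{sec:sigma} and \ref{sec:PDE} construct the surface tension and prove Theorem \ref{th:PDE}.

\section{Model and results}\label{sec:model}

\subsection{Linear extensions and order polytope}
Let $(P,\preceq)$ be a poset with $n\ge2$ elements. Its width $w$ is the largest size of an antichain. We set
\[
\alpha=w/n,\qquad \ell=\log(e/\alpha).
\]
A function $y$ is \emph{monotone} if $y(x)\le y(x')$ whenever $x\preceq x'$. A linear extension is a monotone bijection $\eta:P\to\{1,\dots,n\}$, and $\eta(x)$ is the rank of $x$. On $\R^P$ we write $|y|$ for the Euclidean norm and $\|y\|^2=|y|^2/n$.

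The order polytope $K=K(P)$ is the set of monotone $y\in[0,1]^P$. It is triangulated by the simplices
\[
\Delta_\eta=\{0\le y(\eta^{-1}(1))\le\dots\le y(\eta^{-1}(n))\le1\},
\]
one for each linear extension \cite{Stanley}. The simplex $\Delta_\eta$ has volume $1/n!$ and barycentre $X(\eta)=\eta/(n+1)$. To a probability measure $\mu$ on linear extensions we associate the density $f_\mu$ on $K$ that equals $n!\,\mu(\eta)$ on $\Delta_\eta$. Its mean is $\mu(X)$.

We write $S(f)=-\int f\log f$ for the entropy of a density and $H(\cdot|\cdot)$ for relative entropy.

\begin{Definition}
For $m$ in the interior $K^\circ$ of $K$, let
\[
\Phi(m)=\sup_{\theta\in\R^P}\Big\{\theta\cdot m-\log\int_Ke^{\theta\cdot y}dy\Big\},
\]
and let $\nu_m$ be the probability density on $K$ proportional to $e^{\nabla\Phi(m)\cdot y}$.
\end{Definition}

The function $\Phi$ is also called the entropic barrier of $K$. It is smooth and strictly convex, it tends to $+\infty$ at $\partial K$, and $\nu_m$ has mean $m$ (see \cite{BE}). For a density $f$ on $K$ with mean $\bar m$, the definitions give
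\begin{equation}\label{eq:relent}
0\le H(f|\nu_m)=-S(f)-\Phi(m)-\nabla\Phi(m)\cdot(\bar m-m).
\end{equation}
In particular $S(\nu_m)=-\Phi(m)$ and $S(f)\le-\Phi(\bar m)$.

\subsection{The dynamics}
\begin{Definition}
For each $k\in\{1,\dots,n-1\}$, at rate $n(n+1)$, the elements of ranks $k$ and $k+1$ exchange their ranks if they are incomparable.
\end{Definition}

One unit of time thus corresponds to about $n^3$ attempted exchanges. The chain is irreducible and reversible for the uniform measure. We denote its generator by $\cL$. The initial state $\eta_0$ is deterministic and arbitrary. We write $\mu_t$ for the law of $\eta_t$, and
\[
X_t=X(\eta_t),\qquad f_t=f_{\mu_t}.
\]

\subsection{Hydrodynamic limit}
Let $m_t$ solve
\begin{equation}\label{eq:flow}
\dot m_t=-\nabla\Phi(m_t),\qquad m_0=X_0.
\end{equation}
The solution exists for all $t\ge0$, because the sublevel sets of $\Phi$ are compact in $K^\circ$.

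\begin{Theorem}\label{th:main}
There is a universal constant $C$ such that the following holds for every poset and every initial state.
\begin{enumerate}
\item[(i)] The ranks follow the flow \eqref{eq:flow}:
\[
\sup_{t\ge0}\ \E\|X_t-m_t\|^2\le C\sqrt\alpha\,\ell^2.
\]
\item[(ii)] Local equilibrium holds in the sense that, for $T\ge\alpha$,
\[
\frac1n\int_\alpha^TH(f_t|\nu_{m_t})\,dt\le C(1+T)\sqrt\alpha\,\ell .
\]
\item[(iii)] For every $t>0$ and every $m\in\R^P$,
\[
\E\|X_t-m\|^2\ge\frac{\alpha}{2\pi e}\exp\Big(-\frac{2+20/t}{\alpha}\Big)-\frac1n.
\]
\end{enumerate}
\end{Theorem}

Consider any sequence of posets with $n\to\infty$, and fix $t>0$. By (i) and (iii), $X_t$ is asymptotically deterministic in the norm $\|\cdot\|$ if and only if $w/n\to0$.

\subsection{Posets in $\R^d$}
Let $d\ge2$ and let $\cC\subset\R^d$ be a closed convex cone with non-empty interior that contains no line. We order $\R^d$ by setting $x\preceq x'$ if $x'-x\in\cC$. For a slope $p\in\R^d$ put
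\[
\kappa(p)=\min\{p\cdot z:\ z\in\cC,\ |z|=1\},\qquad \bS=\{p:\kappa(p)>0\}.
\]
The closure $\overline\bS$ is the dual cone of $\cC$. Let $\Lambda$ be either the lattice $(\Z+\frac12)^d$ or a Poisson process of unit intensity, and let $D\subset\R^d$ be a non-empty bounded open set whose boundary has measure zero.

Let $\cM\subset\mathbb L^2(D)$ be the set of restrictions of monotone functions $u:\R^d\to[0,1]$. Such functions are differentiable almost everywhere. This is proved in \cite{CC} for the orthant, and $\cC$ contains an invertible linear image of the orthant. The gradient lies in $\overline\bS$. It is locally integrable, since $u$ is bounded and monotone along $d$ independent directions. Below, $\nabla u$ always denotes this pointwise gradient.

Given finite sets $P_L\subset\Lambda$, $L\in\mathbb N$, and $y_L\in K(P_L)$, we write $y_L\to u$ if
\[
L^{-d}\sum_{x\in P_L}|y_L(x)-u(x/L)|^2\longrightarrow0.
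\]

\begin{Assumption}\label{ass}
For every $\delta>0$ and all large $L$, the set $P_L$ contains every $x\in\Lambda\cap LD$ with $\dist(x/L,\partial D)>\delta$, and it contains no $x$ with $\dist(x/L,D)>\delta$. The initial states satisfy $X_0\to u_0$ for some $u_0\in\cM$.
\end{Assumption}

The second requirement can always be met along a subsequence, see Section \ref{sec:PDE}. For the lattice and the orthant, the assumption covers rescaled skew Young diagrams in dimension $d$, whose linear extensions are the standard tableaux.

In Section \ref{sec:sigma} we define a deterministic convex function $\sigma:\overline\bS\to\R\cup\{+\infty\}$, finite on $\bS$. It depends only on $\cC$ and on which of the two point sets is used. Set
\[
\cF(u)=\int_D\sigma(\nabla u)\,dx\quad\text{for }u\in\cM,\qquad \cF=+\infty\text{ on }\mathbb L^2(D)\setminus\cM .
\]

\begin{Theorem}\label{th:PDE}
\begin{enumerate}
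\item[(i)] The functional $\cF$ is convex and lower semicontinuous, and the closure of its domain is $\cM$. Hence every $u_0\in\cM$ starts a unique $\mathbb L^2(D)$ gradient flow $(u_t)_{t\ge0}$ of $\cF$.
\item[(ii)] For almost every $\Lambda$, under Assumption \ref{ass} and for every $t\ge0$,
\[
\lim_{L\to\infty}L^{-d}\,\E\sum_{x\in P_L}|X_t(x)-u_t(x/L)|^2=0.
\]
The expectation is over the dynamics only.
\item[(iii)] For the planar lattice and $\cC=[0,\infty)^2$,
\begin{equation}\label{eq:young}
\sigma(p)=-1-\log\Big(\frac{p_1+p_2}{\pi}\,\sin\frac{\pi p_1}{p_1+p_2}\Big).
\end{equation}
For the Poisson process, up to additive constants,
\begin{align}
\sigma(p)&=-\frac1d\sum_{i=1}^d\log p_i&&\text{if }\cC=[0,\infty)^d,\label{eq:orth}\\
\sigma(p)&=-\frac12\log(p_1^2-p_2^2-\dots-p_d^2)&&\text{if }\cC=\{z:z_1\ge|(z_2,\dots,z_d)|\}.\label{eq:lor}
\end{align}
\end{enumerate}
\end{Theorem}

Recall from \cite{Brezis,AGS} that the gradient flow in (i) is the only continuous curve starting at $u_0$ such that, for all $s<t$ and all $v$ with $\cF(v)<\infty$,
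\begin{equation}\label{eq:EVI}
\tfrac12\|u_t-v\|_{\mathbb L^2}^2-\tfrac12\|u_s-v\|_{\mathbb L^2}^2\le\int_s^t\big(\cF(v)-\cF(u_r)\big)dr.
\end{equation}

\begin{Remark}
This is the meaning that we give to \eqref{eq:PDE}, boundary conditions included. It allows initial profiles with jumps or with $\cF(u_0)=\infty$, such as the tableau filled row by row. We do not prove that $u_t$ is smooth. In the three cases of (iii), equation \eqref{eq:PDE} holds classically in any open set where $u$ is smooth and $\nabla u\in\bS$, because small compactly supported perturbations there stay in $\cM$. For \eqref{eq:orth} and \eqref{eq:lor} it reads
\[
\partial_tu=\frac1d\sum_{i=1}^d\frac{\partial_i^2u}{(\partial_iu)^2}
\qquad\text{and}\qquad
\partial_tu=-\partial_i\Big(\frac{\partial^iu}{\partial^ju\,\partial_ju}\Big).
\]
In the second equation, repeated indices are summed and raised with the Minkowski metric of signature $(+,-,\dots,-)$. The function \eqref{eq:young} is the bead model entropy of \cite{Sun,Gordenko}, up to sign and a change of coordinates.
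\end{Remark}

\subsection{Outline of the proof}
The drift of $|X_t-m|^2$ depends only on which exchanges are forbidden (Lemma \ref{le:grad}). We bound it by the difference between the entropy of $f_t$ and the log-volume of any convex set $G\subset K$. The error is proportional to the sup-norm radius of $G$ around $m$ (Proposition \ref{prop:key}). If the width is small, then $G$ can be chosen with small radius and with log-volume almost $-\Phi(m)$ (Lemma \ref{le:box}). For $m=m_t$ the main terms add up to minus a relative entropy, which gives Theorem \ref{th:main}. Theorem \ref{th:PDE} then reduces to the convergence of $\Phi$, suitably rescaled, to $\cF$.

\section{Time derivative of the $\mathbb L^2$ distance}\label{sec:der}

\subsection{A gradient identity}
Fix a linear extension $\eta$ and let $x_k=\eta^{-1}(k)$. For $0\le k\le n$ define the affine functions
\[
g_k(y)=y(x_{k+1})-y(x_k),
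\]
with the conventions $y(x_0)=0$ and $y(x_{n+1})=1$. They sum to $1$, and $\Delta_\eta$ is the set where all of them are non-negative. Call $k$ \emph{blocked} if $k\in\{0,n\}$ or $x_k\prec x_{k+1}$, and \emph{free} otherwise. Let $\cB(\eta)$ be the set of blocked indices. Then
\begin{equation}\label{eq:blocked}
g_k\ge0\text{ on all of }K\qquad\text{for }k\in\cB(\eta).
\end{equation}

\begin{Lemma}\label{le:grad}
For $m\in\R^P$ let $U_m(\eta)=\frac12|X(\eta)-m|^2$. Then
\[
\cL U_m(\eta)=n-n\sum_{k\in\cB(\eta)}g_k(m).
\]
\end{Lemma}

\begin{proof}
The exchange at a free index $k$ raises $X(x_k)$ and lowers $X(x_{k+1})$, each by $1/(n+1)$. Since $g_k(X)=1/(n+1)$, it changes $U_m$ by
\[
\frac{g_k(m)-g_k(X)}{n+1}+\frac1{(n+1)^2}=\frac{g_k(m)}{n+1}.
\]
Multiply by $n(n+1)$, sum over the free indices and use $\sum_kg_k=1$.
\end{proof}

\subsection{A transport inequality}
For a strictly positive probability measure $\mu$ on linear extensions, the entropy production is
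\[
I(\mu)=n(n+1)\sum_{\eta\sim\eta'}(\mu(\eta)-\mu(\eta'))(\log\mu(\eta)-\log\mu(\eta')).
\]
The sum is over unordered pairs that differ by one exchange. We have $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$, and each $\eta$ has at most $n$ neighbours. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:CS}
\sum_{\eta\sim\eta'}|\mu(\eta)-\mu(\eta')|\le\Big(\frac{I(\mu)}{4n^2}\Big)^{1/2}(2n)^{1/2}.
\end{equation}

\begin{Proposition}\label{prop:key}
Let $m\in K$, and let $G\subset K$ be a closed convex set of positive volume such that $|y-m|_\infty\le r$ for all $y\in G$. Then
\[
\mu(\cL U_m)\le S(f_\mu)-\log\vol G+r\sqrt{2nI(\mu)}.
\]
\end{Proposition}

\begin{proof}
Write $f=f_\mu$. By Brenier's theorem \cite{Brenier}, there is a convex function $\psi$ on $\R^P$ whose gradient takes values in $G$ and maps $f$ to the uniform law on $G$. By McCann's change of variables formula \cite{McCann}, its almost everywhere Hessian satisfies $\det D^2\psi=f\vol G$ almost everywhere on $K$. Applying $\lambda\ge1+\log\lambda$ to the eigenvalues, we get
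\[
\operatorname{tr}D^2\psi\ge n+\log f+\log\vol G .
\]
Let $\chi_\tau$ be a standard mollifier and $V_\tau=\chi_\tau*\nabla\psi$. This field is smooth, and it takes values in $G$ because $G$ is convex. The distributional Laplacian of $\psi$ is a non-negative measure whose absolutely continuous part is $\operatorname{tr}D^2\psi$. Fatou's lemma gives
\begin{equation}\label{eq:lower}
\liminf_{\tau\to0}\int f\dv V_\tau\ge n-S(f)+\log\vol G .
\end{equation}

We now bound the same integral from above. Let $F_k$ be the facet $\{g_k=0\}$ of $\Delta_\eta$. Its outer unit normal is $-\nabla g_k/|\nabla g_k|$, and the height of $\Delta_\eta$ over it is $1/|\nabla g_k|$. Its area is therefore $n|\nabla g_k|\vol\Delta_\eta$. Write $\langle\cdot\rangle$ for the average over a set. The divergence theorem for the field $V_\tau-m$ gives
\begin{equation}\label{eq:div}
\langle\dv V_\tau\rangle_{\Delta_\eta}=n\sum_{k=0}^n\big\langle g_k(m)-g_k(V_\tau)\big\rangle_{F_k}.
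\end{equation}
If $k$ is blocked, the $k$-th average is at most $g_k(m)$, by \eqref{eq:blocked}.

If $k$ is free, then $F_k$ is also a facet of $\Delta_{\eta'}$, where $\eta'$ is obtained by the exchange at $k$. The functions $g_k$ associated with $\eta$ and $\eta'$ are opposite. So the $k$-th averages for $\eta$ and $\eta'$ are opposite, and their absolute value is at most $2r$.

Multiplying \eqref{eq:div} by $\mu(\eta)$ and summing, we obtain
\[
\int f\dv V_\tau\le n\,\mu\Big(\sum_{k\in\cB}g_k(m)\Big)+2nr\sum_{\eta\sim\eta'}|\mu(\eta)-\mu(\eta')|.
\]
By Lemma \ref{le:grad} and \eqref{eq:CS}, the right-hand side is at most $n-\mu(\cL U_m)+r\sqrt{2nI(\mu)}$. Comparison with \eqref{eq:lower} ends the proof.
\end{proof}

\subsection{Decay of the entropy}
Let
\[
h(t)=\frac1n\big(\log\vol K-S(f_t)\big).
\]
Then $nh(t)$ is the relative entropy of $\mu_t$ with respect to the uniform measure. In particular $h$ is bounded, non-negative and non-increasing, and $nh'(t)=-I(\mu_t)$ for $t>0$. The initial value $h(0)$ can be of order $\log n$. The next bound removes this dependence on $n$.

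\begin{Corollary}\label{cor:ent}
For every poset and every $t>0$,
\[
h(t)\le\frac{10}t,\qquad \int_t^{2t}\sqrt{-2h'(s)}\,ds\le\sqrt{20}.
\]
\end{Corollary}

\begin{proof}
Proposition \ref{prop:key}, with $G=K$, $r=1$ and any $m\in K$, gives
\[
\frac12\frac d{dt}\E\|X_t-m\|^2\le-h(t)+\sqrt{-2h'(t)}.
\]
By the Cauchy--Schwarz inequality, $\int_t^{2t}\sqrt{-2h'}\le\sqrt{2th(t)}$. Since $\|X_t-m\|\le1$, integration over $[t,2t]$ yields
\[
t\,h(2t)\le\tfrac12+\sqrt{2t\,h(t)}.
\]
For any $T$, the finite number $A=\sup_{t\le T}th(t)$ thus satisfies $A\le1+2\sqrt{2A}$. Hence $A\le(\sqrt2+\sqrt3)^2<10$, and both claims follow.
\end{proof}

\section{Posets of small width}\label{sec:width}

We now choose the set $G$ in Proposition \ref{prop:key}. We do not need $\nu_m$ itself to be concentrated: convexity lets us replace it by a concentrated law with nearly the same entropy.

\begin{Lemma}\label{le:box}
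For $m\in K^\circ$ let $G_m=\{y\in K:|y-m|_\infty\le\sqrt\alpha\}$. Then
\[
\log\vol G_m\ge-\Phi(m)-4n\sqrt\alpha\,\ell .
\]
\end{Lemma}

\begin{proof}
Let $q=\lceil\alpha^{-1/2}\rceil$ and cut $[0,1]^P$ into closed cubes of side $1/q$. Let $K_1,\dots,K_N$ be those intersections of these cubes with $K$ that have positive volume. They are indexed by monotone maps $P\to\{1,\dots,q\}$. By Dilworth's theorem, $P$ can be partitioned into $w$ chains, of sizes $n_1,\dots,n_w$. Therefore
\[
\log N\le\sum_{i=1}^w\log\binom{n_i+q}{q}\le wq\log\Big(e\Big(1+\frac n{wq}\Big)\Big)\le4n\sqrt\alpha\,\ell .
\]

Let $\lambda_j=\nu_m(K_j)$, and let $\nu^j$ be $\nu_m$ conditioned on $K_j$. The Minkowski combination $\sum_j\lambda_jK_j$ is contained in $K$ and in a cube of side $1/q$. It contains $m$, because the mean of $\nu^j$ lies in $K_j$. Hence it is contained in $G_m$. By the Brunn--Minkowski inequality,
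\[
\log\vol G_m\ge\sum_j\lambda_j\log\vol K_j\ge\sum_j\lambda_jS(\nu^j)=S(\nu_m)+\sum_j\lambda_j\log\lambda_j .
\]
The last expression is at least $-\Phi(m)-\log N$.
\end{proof}

Inserting $G=G_m$ in Proposition \ref{prop:key}, we have obtained the following.

\begin{Proposition}\label{prop:evi}
For all $m\in K^\circ$ and $t>0$,
\[
\frac1n\mu_t(\cL U_m)\le\frac{\Phi(m)+S(f_t)}n+\sqrt\alpha\,\Big(4\ell+\sqrt{-2h'(t)}\Big).
\]
\end{Proposition}

\section{Conclusion of the proof of Theorem \ref{th:main}}\label{sec:concl}

In this section $C$ denotes universal constants, and $\cD(t)=\E\|X_t-m_t\|^2$.

\subsection{Short times}
Lemma \ref{le:grad} and \eqref{eq:blocked} give $\cL U_{X_0}\le n$, so $\E\|X_t-X_0\|^2\le2t$.

The flow obeys the same bound. Indeed, for $z\in K$ the field $(y-z)\nu_m(y)$ points outwards on $\partial K$. The integral of its divergence is therefore non-negative, that is,
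\[
n+\nabla\Phi(m)\cdot(m-z)\ge0.
\]
Thus $\frac d{dt}|m_t-z|^2\le2n$, and
\begin{equation}\label{eq:holder}
\|m_t-m_s\|^2\le2|t-s|.
\end{equation}
It follows that $\cD(t)\le8t$, which proves (i) for $t\le\alpha$.

\subsection{Intermediate times}
By \eqref{eq:flow},
\[
\frac12\cD'(t)=\frac1n\mu_t(\cL U_{m_t})+\frac1n\nabla\Phi(m_t)\cdot(\E X_t-m_t).
\]
The density $f_t$ has mean $\E X_t$. So Proposition \ref{prop:evi} and \eqref{eq:relent} give
\begin{equation}\label{eq:mainineq}
\frac12\cD'(t)+\frac1nH(f_t|\nu_{m_t})\le\sqrt\alpha\,\Big(4\ell+\sqrt{-2h'(t)}\Big).
\end{equation}
Cover $[\alpha,T]$ by intervals of the form $[s,2s]$. Corollary \ref{cor:ent} shows that
\[
\int_\alpha^T\sqrt{-2h'}\le C\log(2T/\alpha)\le C(1+T)\ell.
\]
Integrating \eqref{eq:mainineq} and using $\cD(\alpha)\le8\alpha$, we get
\[
\frac12\cD(T)+\frac1n\int_\alpha^TH(f_t|\nu_{m_t})\,dt\le C(1+T)\sqrt\alpha\,\ell .
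\]
This proves (ii), and it proves (i) for $t\le1+2\ell$.

\subsection{Long times}
Let $m_*$ be the barycentre of $K$. Then $\nu_*=\nu_{m_*}$ is the uniform density and $\Phi(m_*)=-\log\vol K$. For every density $f$ on $K$, the quadratic Wasserstein distance satisfies
\begin{equation}\label{eq:T2}
W_2^2(f,\nu_*)\le H(f|\nu_*).
\end{equation}
To see this, condition the standard Gaussian measure of $\R^P$ on the convex cone of monotone functions. The result has a log-concave density with respect to the Gaussian, so it satisfies Talagrand's inequality $W_2^2\le2H$ \cite{OV,CE}. Now apply the Gaussian distribution function to each coordinate. This map is injective and $(2\pi)^{-1/2}$-Lipschitz, and it sends the conditioned measure to $\nu_*$. This gives \eqref{eq:T2}.

By \eqref{eq:T2} and convexity,
\[
|m-m_*|^2\le H(\nu_m|\nu_*)=\Phi(m)-\Phi(m_*)\le\nabla\Phi(m)\cdot(m-m_*).
\]
Hence $\|m_t-m_*\|^2\le e^{-2t}$.

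Next let $\cD_*(t)=\E\|X_t-m_*\|^2$, and let $\bar f$ be the uniform density on $G_{m_*}$. Lemma \ref{le:box} gives $H(\bar f|\nu_*)\le4n\sqrt\alpha\,\ell$. By Jensen's inequality on each simplex, the triangle inequality and \eqref{eq:T2},
\begin{align*}
\cD_*(t)\le\frac1nW_2^2(f_t,\delta_{m_*})&\le\frac3n\Big(W_2^2(f_t,\nu_*)+W_2^2(\nu_*,\bar f)+W_2^2(\bar f,\delta_{m_*})\Big)\\
&\le3h(t)+C\sqrt\alpha\,\ell .
\end{align*}
Apply Proposition \ref{prop:evi} with $m=m_*$, for which the first term on the right is $-h(t)$. Using $\sqrt{2a}\le1+a$, we find
\[
\cD_*'(t)\le-\tfrac23\cD_*(t)+C\sqrt\alpha\,\ell-2\sqrt\alpha\,h'(t).
\]
Since $\cD_*(1)\le1$ and $h(1)\le10$, it follows that $\cD_*(t)\le e^{-2(t-1)/3}+C\sqrt\alpha\,\ell$ for $t\ge1$. For $t\ge1+2\ell$ we conclude that
\[
\cD(t)\le2\cD_*(t)+2e^{-2t}\le C\sqrt\alpha\,\ell.
\]
The proof of (i) is complete.

\subsection{Necessity of small width}
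Let $A$ be an antichain of size $w$. The chain polytope $\widehat K(P)$ consists of the non-negative vectors whose sum along every chain is at most $1$. Stanley \cite{Stanley} proved that $\vol\widehat K(P)=\vol K(P)$. A chain meets $A$ at most once, so
\[
\tfrac12\big(\widehat K(P\setminus A)\times[0,1]^A\big)\subset\widehat K(P).
\]
The marginal density of $\nu_*$ on the coordinates in $A$ is therefore at most $\vol K(P\setminus A)/\vol K(P)\le2^n$.

Let $Y$ have density $f_t$, and let $f^A$ be the density of its restriction to $A$. Relative entropy decreases when one takes marginals, so
\[
S(f^A)\ge-nh(t)-n\log2\ge-n(1+10/t).
\]
Among laws with a given total variance, the isotropic Gaussian has the largest entropy. Hence
\[
\sum_{x\in A}\operatorname{Var}Y(x)\ge\frac w{2\pi e}\,e^{2S(f^A)/w}\ge\frac w{2\pi e}\exp\Big(-\frac{2+20/t}\alpha\Big).
\]
Given the simplex that contains $Y$, each coordinate $Y(x)$ is an order statistic of $n$ uniform variables, with variance at most $1/n$. Thus $\operatorname{Var}X_t(x)\ge\operatorname{Var}Y(x)-1/n$, and (iii) follows. \qed

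\section{The surface tension}\label{sec:sigma}

The rest of the proof concerns only volumes and deterministic flows. The volume estimates are of the kind used in variational principles for random surfaces \cite{CKP,Sun}. We prove them in the form that we need. Constants may now depend on $d$, $\cC$ and $D$.

\subsection{Some preliminary estimates}
A \emph{cell} is a set $z+[0,1)^d$ with $z\in\Z^d$. For a half-open box $Q$, let $Q^L$ be the union of the cells with $z\in LQ$. For $x\in\Lambda$, let $N_x$ be the number of points of $\Lambda$ in the cell of $x$. Let $r_x\le1/2$ be the smaller of the distance from $x$ to the boundary of its cell and half the distance from $x$ to the nearest other point of $\Lambda$.

By the ergodic theorem and approximation by rational boxes, the following holds almost surely, for all bounded sets $U$ whose boundary has measure zero:
\begin{equation}\label{eq:erg}
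\frac{\#(\Lambda\cap LU)}{L^d}\to|U|,\qquad \limsup_{L\to\infty}\frac1{L^d}\sum_{x\in\Lambda\cap LU}\big(N_x+|\log r_x|\big)\le C|U|.
\end{equation}
Fix a rational cube $B$ whose interior contains $\overline D$ and $[0,1]^d$. Put $M_L=L^{-d}\sum_{x\in\Lambda\cap B^L}N_x$. This sequence is bounded almost surely and in mean.

\begin{Lemma}\label{le:chains}
Let $R\subset\Lambda\cap B^L$ have $\beta L^d$ points. Then $R$ has width at most $C(1+M_L)L^{d-1/2}$, and
\[
\log\vol K(R)+\#R\,\log L\le C\beta^{1/4}M_L^{1/2}L^d.
\]
\end{Lemma}

\begin{proof}
Choose $v\in\Z^d$ with $v+[-1,1]^d\subset\cC$. Every point of a cell precedes every point of the translate of that cell by $v$. The cells of $B^L$ split into at most $CL^{d-1}$ progressions of step $v$.

Number the points of $R$ within each cell, and let $R_j$ be the set of points numbered $j$. Then $R_j$ is a union of at most $CL^{d-1}$ chains. Writing $\#R_j=\beta_jL^d$, we have $\sum_jj\beta_j\le M_L$. For any integer $J$, the width of $R$ is thus at most $CJL^{d-1}+M_LL^d/J$. The choice $J=\lceil\sqrt L\rceil$ gives the first claim.

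The order polytope of a chain of size $k$ has volume $1/k!\le(e/k)^k$. Drop all relations between different chains and use the concavity of $k\log(e/k)$. This gives
\[
\frac{\log\vol K(R)+\#R\,\log L}{L^d}\le\sum_j\beta_j\log\frac C{\beta_j}\le C\sum_j\beta_j^{3/4}.
\]
By H\"older's inequality, the last sum is at most
\[
\Big(\sum_j\beta_j\Big)^{1/4}\Big(\sum_jj\beta_j\Big)^{1/2}\Big(\sum_jj^{-2}\Big)^{1/4}.\qedhere
\]
\end{proof}

\subsection{Definition of $\sigma$}
Let $p\in\bS$ and $0<b\le\kappa(p)$. For a box $Q$ that is a union of cells, let $Z_Q(p,b)$ be the volume of the set of $\zeta\in\R^{\Lambda\cap Q}$ such that
\begin{equation}\label{eq:Z}
x\mapsto p\cdot x+\zeta(x)\text{ is monotone},\qquad|\zeta(x)|\le b\dist(x,\partial Q).
\end{equation}
We set $Z_Q=1$ if $\Lambda\cap Q$ is empty.

If $x\prec x'$ lie in disjoint boxes $Q$ and $Q'$, then
\[
p\cdot(x'-x)\ge b|x'-x|\ge b\dist(x,\partial Q)+b\dist(x',\partial Q').
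\]
Admissible configurations in disjoint boxes can therefore be joined, and $\log Z_Q$ is superadditive in $Q$. Every $\zeta$ with $|\zeta(x)|\le br_x$ is admissible, which gives an integrable lower bound on $\log Z_Q$. For $Q=[0,1)^d$, the values of $p\cdot x+\zeta$ on $Q^L$ lie in an interval of length $C|p|L$. Lemma \ref{le:chains} then gives
\begin{equation}\label{eq:Zup}
\log Z_{Q^L}(p,b)\le\#(\Lambda\cap Q^L)\log(C|p|)+CM_L^{3/4}L^d.
\end{equation}

By the superadditive ergodic theorem \cite{AK}, there is a finite deterministic number $s_b(p)$ such that, almost surely,
\begin{equation}\label{eq:s}
\lim_{L\to\infty}\frac{\log Z_{Q^L}(p,b)}{|Q|L^d}=s_b(p)
\end{equation}
for cubes $Q$ centred at the origin. The limit is then the same for every box $Q$. Indeed, tiling $Q^L$ by translates of a large fixed cube and by single cells, and using the additive ergodic theorem, gives the lower bound. Applying this lower bound to boxes that fill the complement of $Q$ in a centred cube gives the upper bound.

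From now on, $\Lambda$ is a realization for which \eqref{eq:erg} holds, and \eqref{eq:s} holds for all rational $Q$, $p$ and $b$. Since $s_b(p)$ is non-decreasing in $b$, we can define
\[
\sigma(p)=-\lim_{b\downarrow0}s_b(p),\qquad p\in\bS.
\]

\begin{Lemma}\label{le:sigma}
The function $\sigma$ is convex on $\bS$. For $p\in\bS$, $p'\in\overline\bS$ and $\lambda>0$,
\[
\sigma(p+p')\le\sigma(p),\qquad\sigma(\lambda p)=\sigma(p)-\log\lambda,
\]
and
\begin{equation}\label{eq:sigmabd}
-\log|p|-C\le\sigma(p)\le-\log\kappa(p)+C.
\end{equation}
\end{Lemma}

\begin{proof}
The conditions \eqref{eq:Z} are jointly convex in $(p,\zeta)$. So $\log Z_Q$ is concave in $p$, by the Brunn--Minkowski inequality. Adding $p'$ to $p$ weakens the conditions. Moreover $Z_Q(\lambda p,\lambda b)=\lambda^{\#(\Lambda\cap Q)}Z_Q(p,b)$. The lower bound in \eqref{eq:sigmabd} follows from \eqref{eq:Zup}.

For the upper bound, note that $\zeta$ is admissible if $|\zeta(x)|\le br_x$ within distance $\kappa(p)/b$ of $\partial Q$ and $|\zeta(x)|\le\kappa(p)r_x$ elsewhere. By \eqref{eq:erg}, this gives $s_b(p)\ge\log\kappa(p)-C$ for every $b$.
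\end{proof}

In particular $\sigma$ is continuous on $\bS$. Fix an affine function $\bar u$ with gradient $\bar p\in\bS$ such that $0<\bar u<1$ on $\overline B$. We extend $\sigma$ to $\overline\bS$ by the increasing limit
\[
\sigma(p)=\lim_{\lambda\downarrow0}\sigma(p+\lambda\bar p).
\]
The extension is convex and still satisfies the lower bound in \eqref{eq:sigmabd}. Thus $\cF$ is well defined and convex, with values in $\R\cup\{+\infty\}$.

\subsection{Free boundary values}
Let $Q$ be a cube of side $a$, and let $p'\in\overline\bS$. Denote by $Z^{\rm free}_{Q^L}(p',\varepsilon)$ the volume of the set of $\zeta\in\R^{\Lambda\cap Q^L}$ such that $p'\cdot x+\zeta$ is monotone and $|\zeta|\le\varepsilon aL$.

\begin{Lemma}\label{le:free}
Let $Q$, $p$ and $b$ be rational, with $p-p'\in\bS$ and $0<b\le\kappa(p)$. Let $\delta\in(0,1)$ and $\varepsilon\le\delta\min\{b,\kappa(p-p')\}$. Then
\[
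\limsup_{L\to\infty}\frac{\log Z^{\rm free}_{Q^L}(p',\varepsilon)}{|Q|L^d}\le s_b(p)+C\sqrt\delta .
\]
\end{Lemma}

\begin{proof}
Let $\phi(x)=\min\{1,\dist(x,\partial Q^L)/(\delta aL)\}$, and let $\zeta$ be counted by $Z^{\rm free}_{Q^L}(p',\varepsilon)$. Then $|\phi\zeta|\le b\dist(\cdot,\partial Q^L)$. For $x\prec x'$ and $z=x'-x$, the increment of $p\cdot x+\phi\zeta$ from $x$ to $x'$ is
\begin{multline*}
(p-p')\cdot z+(1-\phi(x))\,p'\cdot z+\phi(x)\big(p'\cdot z+\zeta(x')-\zeta(x)\big)\\
+(\phi(x')-\phi(x))\,\zeta(x').
\end{multline*}
The two middle terms are non-negative. The other two add up to at least $(\kappa(p-p')-\varepsilon/\delta)|z|\ge0$. Hence $\phi\zeta$ satisfies \eqref{eq:Z}, and
\[
\log Z^{\rm free}_{Q^L}(p',\varepsilon)\le\log Z_{Q^L}(p,b)+\sum_{x\in\Lambda\cap Q^L}\log\frac1{\phi(x)}.
\]

Let $d_x$ be the distance from the cell of $x$ to $\partial Q^L$. Since $\dist(x,\partial Q^L)\ge r_x(1+d_x)$,
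\[
\log\frac1{\phi(x)}\le|\log r_x|\,\mathbf 1_{\phi(x)<1}+\log_+\frac{\delta aL}{1+d_x}.
\]
For large $L$, the first terms sum to at most $C\delta|Q|L^d$, by \eqref{eq:erg}. The squares of the second terms, counted once per cell, also sum to at most $C\delta|Q|L^d$. By the Cauchy--Schwarz inequality over cells and \eqref{eq:erg}, the second terms sum to at most $C\sqrt\delta\,|Q|L^d$.
\end{proof}

\section{The limit PDE}\label{sec:PDE}

\subsection{Convergence of the free energy}
Write $n_L=\#P_L$, let $\Phi_L$ be the function $\Phi$ for the poset $P_L$, and set
\[
\cF_L(m)=L^{-d}\big(\Phi_L(m)-n_L\log L\big).
\]
Since $\Phi_L\ge-\log\vol K(P_L)$, Lemma \ref{le:chains} shows that the functions $\cF_L$ are uniformly bounded below. It also shows that the ratio $\alpha$ for $P_L$ tends to zero.

The measures $L^{-d}\sum_{x\in P_L}\delta_{x/L}$ converge weakly to Lebesgue measure on $D$. Monotone functions are continuous almost everywhere, so
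\begin{equation}\label{eq:norms}
y_L\to u,\quad z_L\to v\qquad\Longrightarrow\qquad L^{-d}|y_L-z_L|^2\to\|u-v\|^2_{\mathbb L^2}.
\end{equation}

Every sequence $y_L\in K(P_L)$ has a subsequence that converges to an element of $\cM$. This is Helly's argument. Extend $y_L$ to the monotone function
\[
\bar y_L(z)=\max\big(\{0\}\cup\{y_L(x):x\preceq Lz\}\big)
\]
on $\R^d$, and extract a subsequence that converges at all rational points. Let $u(z)$ be the supremum of the limits at rational points below $z$. By monotonicity, $\bar y_L(z_L)\to u(z)$ whenever $z_L\to z$ and $u$ is continuous at $z$. Hence $y_L\to u$. The same argument shows that $\cM$ is compact in $\mathbb L^2(D)$.

\begin{Proposition}\label{prop:gamma}
Let $u\in\cM$.
\begin{enumerate}
\item[(a)] If $y_L\in K(P_L)^\circ$ and $y_L\to u$, then $\liminf\cF_L(y_L)\ge\cF(u)$. The same holds along subsequences.
\item[(b)] There are $z_L\in K(P_L)^\circ$ with $z_L\to u$ and $\limsup\cF_L(z_L)\le\cF(u)$.
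\end{enumerate}
\end{Proposition}

\begin{proof}[Proof of (a)]
Let $G_L=G_{y_L}$ be the set of Lemma \ref{le:box}. Its elements are within $o(1)$ of $y_L$ in sup norm, and
\begin{equation}\label{eq:GL}
-\cF_L(y_L)\le L^{-d}\big(\log\vol G_L+n_L\log L\big)+o(1).
\end{equation}
Fix $\lambda,\delta\in(0,1)$. The function $\sigma_\lambda=\sigma(\nabla u+\lambda\bar p)$ is integrable on $D$, by \eqref{eq:sigmabd}. Let $x_0\in D$ be a Lebesgue point of $\sigma_\lambda$ at which $u$ is differentiable, and put $p'=\nabla u(x_0)$. Choose a rational $p$ close to $p'+\lambda\bar p$, and then a small rational $b$, so that
\[
p-p'\in\bS,\qquad s_b(p)\le-\sigma_\lambda(x_0)+\delta .
\]
Take $\varepsilon>0$ as in Lemma \ref{le:free}.

We claim that the following holds for every rational cube $Q\ni x_0$ of small enough side $a$. For all large $L$, every $y\in G_L$ satisfies
\begin{equation}\label{eq:flat}
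|y(x)-u(x_0)-p'\cdot(x/L-x_0)|\le\varepsilon a,\qquad x\in\Lambda\cap Q^L.
\end{equation}
To see this, fix a small $\varepsilon'>0$. For each such $x$, at least $cL^d$ points $x'\in P_L$ satisfy $x'\succeq x$ and $|x'-x|\le\varepsilon'aL$, where $c>0$ does not depend on $x$ or $L$. Since $y_L\to u$, one of them has $y_L(x')\le u(x'/L)+o(1)$, uniformly in $x$. Now use $y_L(x)\le y_L(x')$ and the differentiability of $u$ at $x_0$. If $\varepsilon'$ and $a$ are small, this gives the upper bound in \eqref{eq:flat}. The lower bound is symmetric.

By \eqref{eq:flat}, the projection of $G_L$ on the coordinates in $Q^L$ has volume at most $L^{-\#(\Lambda\cap Q^L)}Z^{\rm free}_{Q^L}(p',\varepsilon)$. For small $a$, Lemma \ref{le:free} and the choice of $x_0$ give
\[
\limsup_{L\to\infty}L^{-d}\log Z^{\rm free}_{Q^L}(p',\varepsilon)\le-\int_Q\sigma_\lambda+C\sqrt\delta\,|Q|.
\]

By Vitali's covering theorem, finitely many disjoint cubes $Q_j$ of this kind, with closures in $D$, cover $D$ up to measure $\delta$. For large $L$, at most $2\delta L^d$ points of $P_L$ lie outside the boxes $Q_j^L$. We bound the volume of the projection of $G_L$ on these points by Lemma \ref{le:chains}. The set $G_L$ is contained in the product of its projections, so \eqref{eq:GL} yields
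\[
\liminf_{L\to\infty}\cF_L(y_L)\ge\int_{\bigcup Q_j}\sigma_\lambda-C\delta^{1/4}.
\]
Let $\delta\to0$. Then let $\lambda\to0$ and use monotone convergence.
\end{proof}

\begin{proof}[Proof of (b)]
Suppose first that $u$ is smooth, with $0<u<1$ and $\nabla u\in\bS$ on $\overline B$. Fix a rational $b>0$ with $2b\le\min_{\overline B}\kappa(\nabla u)$, and fix $\delta\in(0,1)$. Divide $B$ into cubes of small rational side $a$, and let $Q_j$ be those whose closure lies in $D$. Choose rational slopes $p_j$ within distance $Ca$ of $\nabla u$ on $Q_j$, where $C$ depends on $u$. If $a$ is small, then $\kappa(p_j)\ge b$ and $\nabla u-(1-\delta)p_j\in\bS$ in a neighbourhood of $\overline{Q_j}$.

Let $G$ be the convex set of functions
\[
y(x)=u(x/L)+(1-\delta)\,\zeta(x)/L,\qquad x\in P_L,
\]
such that $\zeta$ satisfies \eqref{eq:Z} with slope $p_j$ in each $Q_j^L$, and $|\zeta(x)|\le br_x$ at the remaining points.

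These functions are monotone. Within $Q_j^L$, the function $Ly$ is the sum of the two monotone functions
\[
(1-\delta)(p_j\cdot x+\zeta)\qquad\text{and}\qquad Lu(x/L)-(1-\delta)p_j\cdot x.
\]
For any other pair $x\prec x'$ we have $|\zeta(x)|+|\zeta(x')|\le b|x'-x|$, whereas $Lu(\cdot/L)$ increases by at least $2b|x'-x|$. Moreover $|y-u(\cdot/L)|\le ba$ for large $L$. So $G\subset K(P_L)$ if $a$ is small.

Let $z_L$ be the barycentre of $G$. By \eqref{eq:relent}, $\Phi_L(z_L)\le-\log\vol G$. Using \eqref{eq:erg}, \eqref{eq:s} and $s_b\ge-\sigma$, we find
\[
\limsup_{L\to\infty}\cF_L(z_L)\le\sum_j|Q_j|\,\sigma(p_j)-|D|\log(1-\delta)+C(1+|\log b|)\,\Big|D\setminus\bigcup_jQ_j\Big|.
\]
The right-hand side tends to $\cF(u)$ as $a\to0$ and then $\delta\to0$. A diagonal choice proves (b) for this $u$.

For general $u\in\cM$, the previous case applies to
\[
u_{\lambda,\tau}=(1-\lambda)\,\chi_\tau*u+\lambda\bar u,\qquad\lambda\in(0,1).
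\]
As $\tau\to0$, $\nabla(\chi_\tau*u)$ tends to $\nabla u$ wherever $u$ is differentiable. By \eqref{eq:sigmabd}, $\sigma(\nabla u_{\lambda,\tau})$ is bounded above uniformly in $\tau$. Fatou's lemma and convexity give
\[
\limsup_{\tau\to0}\cF(u_{\lambda,\tau})\le(1-\lambda)\cF(u)+\lambda|D|\,\sigma(\bar p).
\]
Since $u_{\lambda,\tau}\to u$ in $\mathbb L^2(D)$ as $\lambda,\tau\to0$, a second diagonal choice ends the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:PDE}, parts (i) and (ii)}
The approximations $u_{\lambda,\tau}$ show that the domain of $\cF$ is dense in the closed set $\cM$. Suppose that $u^k\to u$ in $\cM$. Part (b) of Proposition \ref{prop:gamma} and a diagonal choice give $z_L\to u$ with $\liminf\cF_L(z_L)\le\liminf\cF(u^k)$. Part (a) then shows that $\cF$ is lower semicontinuous. This proves (i).

Let $m^L_t$ be the flow \eqref{eq:flow} for $P_L$. By \eqref{eq:holder} and compactness, every subsequence has a further subsequence along which $m^L_t\to\tilde u_t$ for all $t$. Here $\tilde u$ is a continuous curve in $\cM$ with $\tilde u_0=u_0$.

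Let $\cF(v)<\infty$, and let $z_L\to v$ be given by Proposition \ref{prop:gamma}(b). Convexity of $\Phi_L$ gives
\[
\frac{|m^L_t-z_L|^2-|m^L_s-z_L|^2}{2L^d}\le\int_s^t\big(\cF_L(z_L)-\cF_L(m^L_r)\big)dr.
\]
We pass to the limit using \eqref{eq:norms}, Proposition \ref{prop:gamma}(a) and Fatou's lemma. This shows that $\tilde u$ satisfies \eqref{eq:EVI}. Hence $\tilde u=u$, and $m^L_t\to u_t$ along the whole sequence. Since $\alpha\to0$ and $n_L/L^d\to|D|$, Theorem \ref{th:main}(i) gives (ii).

\subsection{Proof of Theorem \ref{th:PDE}, part (iii)}
Let $\Lambda$ be the Poisson process, and let $A$ be a linear map with $\det A=1$ and $A\cC=\cC$. Then $A\Lambda$ has the same law as $\Lambda$, and $A$ is an isomorphism between the posets $\Lambda\cap LD$ and $A\Lambda\cap L\,AD$. Apply Proposition \ref{prop:gamma} to both. The value of $\cF$ at a profile $u$ on $AD$ must equal its value at $u\circ A$ on $D$. Taking $u$ affine on $AD$ gives $\sigma(A^{T}p)=\sigma(p)$ for small $p\in\bS$, and then for all $p\in\bS$ by Lemma \ref{le:sigma}.

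Positive diagonal matrices of determinant one act transitively on the level sets of $p_1\cdots p_d$ in the open orthant. Proper orthochronous Lorentz transformations act transitively on the level sets of $p_1^2-p_2^2-\dots-p_d^2$ in the open light cone. Together with $\sigma(\lambda p)=\sigma(p)-\log\lambda$, this gives \eqref{eq:orth} and \eqref{eq:lor}.

It remains to treat the planar lattice. Let $Q=[0,1)^2$ and let $q\in\bS$ be rational. Lemma \ref{le:free}, the continuity of $\sigma$ and the bound $Z_{Q^L}(q,b)\le Z^{\rm free}_{Q^L}(q,\varepsilon)$ for $b\le\varepsilon$ show that
\[
L^{-2}\log Z^{\rm free}_{Q^L}(q,\varepsilon)\longrightarrow-\sigma(q)
\]
as $L\to\infty$ and then $\varepsilon\to0$.

We compare this volume with the known entropy of lozenge tilings \cite{CKP,CK}. In the same limit, the number of monotone integer arrays on an $L\times L$ square that stay within $\varepsilon L$ of $q\cdot x$ is $\exp(L^2(\ent(q)+o(1)))$, where
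\[
\ent(q)=-\frac1{\pi\rho_3}\sum_{i=1}^3\int_0^{\pi\rho_i}\log(2\sin t)\,dt,\qquad(\rho_1,\rho_2,\rho_3)=\frac{(q_1,q_2,1)}{q_1+q_2+1}.
\]
The integer part of a monotone real array is monotone. Conversely, a monotone integer array stays monotone if we add $x_1+x_2$ and an arbitrary element of $[0,1)$ to each entry. Therefore, for $q_1,q_2>1$,
\[
\ent(q_1-1,q_2-1)\le-\sigma(q)\le\ent(q).
\]
As $\rho_3\to0$ with $\rho_1$ bounded away from $0$ and $1$, a first-order expansion gives
\[
\ent(q)=1+\log\frac{\sin(\pi\rho_1)}{\pi\rho_3}+o(1).
\]
Take $q=\lambda p$, use $\sigma(\lambda p)=\sigma(p)-\log\lambda$, and let $\lambda\to\infty$ through the integers. This proves \eqref{eq:young} for rational $p$, and by continuity for all $p\in\bS$. \qed

\begin{thebibliography}{99}

\bibitem{AK} M. A. Akcoglu, U. Krengel, \emph{Ergodic theorems for superadditive processes}, J. Reine Angew. Math. {\bf 323} (1981), 53--67.

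\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{ASZ} L. Ambrosio, G. Savar\'e, L. Zambotti, \emph{Existence and stability for Fokker--Planck equations with log-concave reference measure}, Probab. Theory Related Fields {\bf 145} (2009), 517--564.

\bibitem{Beran} T. Beran, M. Braun, M. Calisti, N. Gigli, R. J. McCann, A. Ohanyan, F. Rott, C. S\"amann, \emph{A nonlinear d'Alembert comparison theorem and causal differential calculus on metric measure spacetimes}, arXiv:2408.15968.

\bibitem{BLMS} L. Bombelli, J. Lee, D. Meyer, R. D. Sorkin, \emph{Space-time as a causal set}, Phys. Rev. Lett. {\bf 59} (1987), 521--524.

\bibitem{BGMV} M. Braun, N. Gigli, R. McCann, S. Vincini, \emph{Causal Sobolev spaces and gradient flows}, arXiv:2610.21775.

\bibitem{Brenier} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. {\bf 44} (1991), 375--417.

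\bibitem{Brezis} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{BE} S. Bubeck, R. Eldan, \emph{The entropic barrier: exponential families, log-concave geometry, and self-concordance}, Math. Oper. Res. {\bf 44} (2019), 264--276.

\bibitem{BD} R. Bubley, M. Dyer, \emph{Faster random generation of linear extensions}, Discrete Math. {\bf 201} (1999), 81--88.

\bibitem{CK} R. Cerf, R. Kenyon, \emph{The low-temperature expansion of the Wulff crystal in the 3D Ising model}, Comm. Math. Phys. {\bf 222} (2001), 147--179.

\bibitem{CC} Y. Chabrillac, J.-P. Crouzeix, \emph{Continuity and differentiability properties of monotone real functions of several real variables}, Math. Programming Stud. {\bf 30} (1987), 1--16.

\bibitem{CY} C. C. Chang, H.-T. Yau, \emph{Fluctuations of one dimensional Ginzburg--Landau models in nonequilibrium}, Comm. Math. Phys. {\bf 145} (1992).

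\bibitem{CD} S. Chatterjee, A. Dembo, \emph{Nonlinear large deviations}, Adv. Math. {\bf 299} (2016), 396--450.

\bibitem{CKP} H. Cohn, R. Kenyon, J. Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. {\bf 14} (2001), 297--346.

\bibitem{CE} D. Cordero-Erausquin, \emph{Some applications of mass transport to Gaussian-type inequalities}, Arch. Ration. Mech. Anal. {\bf 161} (2002), 257--269.

\bibitem{FaS} M. Fathi, M. Simon, \emph{The gradient flow approach to hydrodynamic limits for the simple exclusion process}, arXiv:1507.06489.

\bibitem{FS} T. Funaki, H. Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. {\bf 185} (1997), 1--36.

\bibitem{Gordenko} A. Gordenko, \emph{Limit shapes of large skew Young tableaux and a modification of the TASEP process}, arXiv:2009.10480.

\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani, M. G. Westdickenberg, \emph{A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit}, Ann. Inst. Henri Poincar\'e Probab. Stat. {\bf 45} (2009), 302--351.

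\bibitem{KK} A. Karzanov, L. Khachiyan, \emph{On the conductance of order Markov chains}, Order {\bf 8} (1991), 7--15.

\bibitem{KL} C. Kipnis, C. Landim, \emph{Scaling limits of interacting particle systems}, Springer, 1999.

\bibitem{Lacoin} H. Lacoin, \emph{Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion}, Ann. Probab. {\bf 44} (2016), 1426--1487.

\bibitem{LT} B. Laslier, F. L. Toninelli, \emph{Lozenge tiling dynamics and convergence to the hydrodynamic equation}, arXiv:1701.05100.

\bibitem{McCann} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. {\bf 128} (1997), 153--179.

\bibitem{MPT} A. Morales, I. Pak, M. Tassy, \emph{Asymptotics for the number of standard tableaux of skew shape and for weighted lozenge tilings}, arXiv:1805.00992.

\bibitem{OV} F. Otto, C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. {\bf 173} (2000), 361--400.

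\bibitem{PR} B. Pittel, D. Romik, \emph{Limit shapes for random square Young tableaux and plane partitions}, arXiv:math/0405190.

\bibitem{Stanley} R. P. Stanley, \emph{Two poset polytopes}, Discrete Comput. Geom. {\bf 1} (1986), 9--23.

\bibitem{Sun} W. Sun, \emph{Dimer model, bead model and standard Young tableaux: finite cases and limit shapes}, arXiv:1804.03414.

\bibitem{Wang} H. Wang, \emph{Optimal mixing of random-to-random shuffling on linear extensions}, arXiv:2611.19829.

\bibitem{Wilson} D. B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. {\bf 14} (2004), 274--325.

\bibitem{Winkler} P. Winkler, \emph{Random orders}, Order {\bf 1} (1985), 317--331.

\end{thebibliography}
\end{document}
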